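# Smooth entire special Lagrangian graphs of bounded slope need not be planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, non-quadratic entire solution of the special Lagrangian equation on $\mathbb R^{26}$ with bounded Hessian. Thus the Bernstein theorem for special Lagrangian graphs of bounded slope fails in every dimension $n\ge 26$.

## 1. Introduction

The gradient graph of $u:\mathbb R^n\to\mathbb R$ is minimal in $\mathbb C^n$ exactly when
$$\mathbb F(D^2u):=\sum_j\arctan\lambda_j(D^2u)$$
is constant [HL]. The Bernstein problem for bounded slope asks whether every smooth entire solution with bounded Hessian is quadratic; see [JX], [Y1] and [M, §4].

**Known results.** The answer is yes for $n\le4$, by Yuan [Y1] and Nadirashvili–Vlăduţ [NV]. In all dimensions it is yes under any of these extra hypotheses:

- convexity [JX, Y1];
- supercritical phase [Y2];
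- suitable restrictions on the eigenvalues [TW, WY, OY].

Bhattacharya, Orriols and Skorobogatova [BOS] recently found, by a computer-assisted proof, a two-homogeneous solution in $C^{1,1}(\mathbb R^5)\setminus C^2$. Dimler and Gaia [DG] used it to produce solutions with several singular points.

These examples are singular, and to my knowledge the smooth problem has remained open for every $n\ge5$. A cone does not automatically give a smooth graph. At subcritical phase, solutions of the Dirichlet problem need not even be $C^1$ [MS].

**Theorem 1.** *There is a real-analytic function $u$ on $\mathbb R^{26}$, not a polynomial of degree at most two, with*
$$\mathbb F(D^2u)=0,\qquad \sup_{\mathbb R^{26}}|D^2u|<\infty .$$

Adding variables gives examples for all $n\ge26$. The rescalings $\lambda^{-2}u(\lambda x)$ show that, in these dimensions, a Hessian bound for smooth solutions gives no interior modulus of continuity for the Hessian. Dimensions $5\le n\le25$ are not settled here.

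**Method.** Like Bryant [B], we study special Lagrangians whose fundamental cubic has a large stabilizer at every point, so that the geometry is governed by a surface. We obtain this symmetry from Cartan's isoparametric ansatz, which [NTV] and [BOS] used for cones. Bryant's $\mathbb Z_3$ family consists of products of a plane curve with a special Legendrian link. Our function $F_3$ below measures the failure to be such a product. The structure equations show that it solves a *linear* equation.

The sign of $F_3$ restricts the directions in which a graph can fold. In the remaining directions we prove an inequality of Ma–Trudinger–Wang type [MTW]. This gives a uniform Hessian bound along a path of self-expanders (compare [CCH, BW]) whose asymptotic cones tend to a special Lagrangian cone. The curvature must blow up along this path, and the blow-up limit is the desired solution.

Decimal constants are rounded in the safe direction. Letters introduced inside a proof are local to it.

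## 2. Reduction to a surface

### 2.1 Invariant potentials

Put $m=8$ and $n=3m+2=26$. The exceptional group $\mathrm F_4$ acts on $\mathbb R^{26}$, the traceless Hermitian $3\times3$ octonionic matrices. Smooth invariant functions correspond to smooth $S_3$-invariant functions on the plane of diagonal matrices. On this plane use polar coordinates $(r,\theta)$ and set
$$\alpha_k=r\sin\big(\theta+(k-1)\tfrac\pi3\big),\qquad \alpha_2=\alpha_1+\alpha_3,\qquad P=4\alpha_1\alpha_2\alpha_3=3x_1^2x_2-x_2^3 .$$
The Hessian of an invariant function $u$ consists of its planar Hessian and the three eigenvalues $\alpha_k(Du)/\alpha_k(x)$, each of multiplicity $m$.

Our entire potentials are also odd, so we work on the sector $0\le\theta\le\pi/6$. They are even across the *wall* $\theta=0$ and odd across the *midline* $\theta=\pi/6$. Put
$$\epsilon=\tfrac\pi6-\theta,\qquad \tau=\tan2\epsilon,\qquad t=\tan3\epsilon .$$
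Let $\Sigma\subset\mathbb C^2$ be the planar gradient graph. Write its points as
$$z=x+iDu=r\big((1+i\ell)e_r-iNe_\theta\big),$$
and set
$$a=\arctan\ell,\quad \sigma=\sin a,\quad \varsigma=\cos a,\quad \nu=\varsigma N,$$
$$\theta_k=\arg\alpha_k(z),\quad \psi=\theta_1+\theta_2+\theta_3,\quad \rho=\log|P(z)| .$$
Then
$$\tan\theta_1=\ell-N\cot\theta,\quad \tan\theta_2=\ell-N\tan\epsilon,\quad \tan\theta_1+\tan\theta_3=2\ell-N(3t-\tan\epsilon).\tag{1}$$

Let $\Theta$ be the Lagrangian angle of $\Sigma$, and put
$$\chi=-\mathbb F(D^2u)=-\Theta-m\psi,\qquad w=x\cdot Du-2u,\qquad R=|z|^2/2 .$$
Note that $dw=\langle iz,dz\rangle$ on $\Sigma$, and $w_r=r(u_{rr}-\ell)$. We call $u$ an *expander* if $\chi=w$.

More generally, suppose $\chi=\chi_0+\kappa w$ with constants $\chi_0,\kappa\ge0$. Write $\nabla$ for the gradient on $\Sigma$ and $\bar\nabla$ for the ambient gradient. The mean curvature of $\Sigma$ is $i\nabla\Theta=(m\bar\nabla\rho+\kappa z)^\perp$. Hence $L=\Delta_\Sigma+\langle\nabla(m\rho+\kappa R),\nabla\,\cdot\,\rangle$ satisfies
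$$Lw=0,\qquad LR=n+2\kappa R,\qquad LG=\operatorname{tr}_\Sigma\bar\nabla^2G+m\langle\bar\nabla\rho,\bar\nabla G\rangle\tag{2}$$
for every ambient function $G$ that is homogeneous of degree zero.

Define
$$F_1=\psi+\frac{3\chi}n=\frac{2\psi-3\Theta}{n},\qquad F_2=-\theta_1-\theta_3,\qquad F_3=\frac{dw\wedge dR}{d\mathrm{Area}} .$$
If $F_1\ge0$ and $\chi\ge0$, then $\Theta=-mF_1-2\chi/n\le0$.

When $N>0$, put $\varphi=\arg z_1-\arg z_2\in(0,\pi)$ and $\mu=\arg(3-z_2^2/z_1^2)$. Then $\psi-3\theta_1=2\varphi+\mu$. Also $\mu\le\pi-2\varphi$ for $\varphi\le\pi/2$, and $\mu\le0$ for $\varphi\ge\pi/2$. Therefore
$$F_1\ge0\quad\Longrightarrow\quad -\theta_1\le\tfrac13\max(2\varphi,\pi)+\chi/n .\tag{3}$$

### 2.2 Two families of comparison planes

Our surfaces will lie in the region
$$\mathcal R:\qquad 0\le N\le\tfrac54,\quad N\tau\le\ell\le\tfrac54\sin2\epsilon,\quad \theta_1+\theta_3\le0,\quad \theta_1\ge-85.2^\circ .$$
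In $\mathcal R$ we have $\theta_1\le0\le\theta_2\le\theta_3\le-\theta_1$. By (1) and $3t\le\cot\theta$,
$$\nu\tau\le\sigma\le\tfrac32\nu t,\qquad \nu t\le\tfrac13\sec\theta_1<4,\qquad \sigma<.735 .\tag{4}$$

The Lagrangian plane $\Pi_0(z)=\operatorname{span}(e^{ia}e_r,-ie_\theta)$ contains $z$. We need a small modification of it where $d:=\sigma-\tau$ is positive. The inequality $\ell\le\frac54\sin2\epsilon$ reads $\sigma\le\frac54\tau(1+\frac{41}{16}\tau^2)^{-1/2}$. So where $d>0$,
$$\sin^22\epsilon<.18,\quad \tau<\sigma<.469,\quad \varsigma>.883,\quad \tau/t>.607,\quad d\le\min(\sigma/5,\,.0402).\tag{5}$$

Along the rotation $c\mapsto e^{-ic}z$,
$$\dot\epsilon=N,\quad \dot\ell=N^2-1-\ell^2,\quad \dot N=-2\ell N,\quad \dot a=\nu^2-1,\quad \dot\theta_k=-1 .$$
Thus $d$, $N$ and $\ell-\frac54\sin2\epsilon$ decrease while $d>0$. Consequently
$$c=12\,d_+(e^{-ic}z)^3$$
defines a $C^2$ function $c(z)\ge0$ near $\mathcal R$. Put $\tilde z=e^{-ic}z$ and $\Pi(z)=e^{ic}\Pi_0(\tilde z)$.

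If $z\in\mathcal R$ and $c>0$, the coordinates of $\tilde z$ satisfy (5), $\sigma\le\frac32\nu t$, and
$$.4\le\nu\le1.25,\qquad (\nu-1)\tau\le1.07\,d .\tag{6}$$
To see the last bound, let $(z_\parallel,z_\perp)$ be coordinates along and across the midline. Then $\operatorname{Im}(z_\parallel^2-z_\perp^2)=2r^2(\ell\cos2\epsilon-N\sin2\epsilon)$. This is nonnegative at $z$, and the rotation changes it by at most $2c|z|^2$. So at $\tilde z$,
$$\sigma-\nu\tau\ge-\frac{c(1+\nu^2)}{\varsigma\cos2\epsilon}\ge-.07d .$$

The phases of $T\Sigma$ relative to $\Pi_0$ and $\Pi$ are
$$\eta_0=\Theta+\tfrac\pi2-a(z),\qquad \eta=\Theta+\tfrac\pi2-a(\tilde z)-2c\le\eta_0 .$$
Put $h_0=\cot\eta_0$ and $h=\cot\eta$.

There is an orthonormal basis $v_1,v_2$ of $\Pi$ such that $e^{i\eta_1}v_1,e^{i\eta_2}v_2$ span $T\Sigma$, with $\eta_1+\eta_2=\eta$. Since $z\in\Pi$, computing in this basis gives
$$F_4:=\sin\eta\,\langle\nabla R,\nabla w\rangle-\cos\eta\,|\nabla w|^2=|z|^2\sin\eta_1\sin\eta_2 .\tag{7}$$
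If $0<\eta\le\pi/2$ and $F_4\ge0$, we may take $\eta_1,\eta_2\in[0,\eta]$. The same statements hold for $\Pi_0$. For a graph with planar Hessian $\mathsf M$,
$$\langle\nabla R,\nabla w\rangle-h_0|\nabla w|^2=\frac{1+\ell^2+N^2}{1-\det\mathsf M+\ell\operatorname{tr}\mathsf M}\;rw_r ,\tag{8}$$
and the denominator is a positive multiple of $\sin\eta_0$.

### 2.3 Good cones and admissible expanders

Let $\mathcal L=g^{ij}\partial_{ij}$, with $g=I+(D^2u)^2$, be the linearization of $\mathbb F$ on $\mathbb R^n$.

An odd invariant function $r^2f(\theta)$, smooth off the origin, is a *good cone* if the following hold on the sector, at $r=1$.

- **(C1)** $f>0$ for $\theta<\pi/6$, the number $q=-f'(\pi/6)$ lies in $(0,5/4)$, and $\frac13\max(2\varphi,\pi)+\chi(0)/n<85.2^\circ$.
- **(C2)** $\eta>0$, and $F_1$ and $F_2$ are bounded below by a positive multiple of $\epsilon$.
- **(C3)** $-\chi'$ is bounded below by a positive multiple of $\theta$, and $-\mathcal L\chi-(h-h_0)|\nabla\chi|^2$ by a positive multiple of $\epsilon$.

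Here $\Theta\le0$ means $f''+4f\le0$. Together with $f'(0)=f(\pi/6)=0$, comparison with $\sin2\epsilon$ gives
$$0\le -f'\tau\le2f\le q\sin2\epsilon .\tag{9}$$
So a good cone lies in $\mathcal R$, by (3).

A smooth entire odd invariant expander is *asymptotic to $f$* if $D^j(u-r^2f)=O(r^{-j})$ at infinity for all $j$. It is *admissible* if $f$ is good and, on the sector,
$$F_1,\ F_2,\ F_3,\ w_r\ge0,\qquad \eta\ge0,\qquad F_4\ge0 .$$
Lemma 3 shows that the first four conditions put $\Sigma$ in $\mathcal R$, so the last two make sense.

## 3. Maximum principles for $F_1,F_2,F_3$

**Lemma 2.** *On an expander with $F_3\ge0$ and $F_3\not\equiv0$, the function $F_3$ is, away from the origin, locally bounded below by a positive multiple of $\theta$.*

*Proof.* Let $C$ be the fundamental cubic of $\Sigma$, with the appropriate sign. Then
$$\nabla^2w=C(\nabla R,\cdot,\cdot),\qquad \nabla^2R=g-C(\nabla w,\cdot,\cdot).$$
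Bochner's formula and (2) give
$$LF_3=\big(2K-\Delta(m\rho+R)+2\big)F_3+2\sum_k\nabla_k\nabla w\wedge\nabla_k\nabla R ,$$
where $K$ is the Gauss curvature. The last sum is bilinear and antisymmetric in $(\nabla w,\nabla R)$, so it is a smooth multiple of $F_3$. Thus $LF_3=VF_3$. Since $F_3$ is even across the midline, the strong maximum principle gives $F_3>0$ for $\theta>0$.

Near the wall use Fermi coordinates $(x,y)$ on $\Sigma$. Then $L=\Delta+(m/y)\partial_y$ plus a bounded drift, and $V=m/y^2+O(1/y)$. Take $b=y\zeta(x)+My^2$, where $\zeta=1$ at a given wall point and $\zeta=-1$ at the ends of a small interval around it. We have
$$(L-V)b=(m+2)M-O(1+My).$$
For large $M$, this and $V$ are positive on $0<y\le1/M$. Comparison on this rectangle bounds $F_3$ below by a positive multiple of $b$. ∎

**Lemma 3.** *An expander asymptotic to a good cone, with $F_1,F_2,F_3,w_r\ge0$, lies in $\mathcal R$. It satisfies $0\le w\le r^2\ell$ and $\Theta\le0$. Moreover $\ell$ is locally bounded below by a positive multiple of $\epsilon$.*

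*Proof.* Along rays, $w$, $u/r^2$ and $\ell$ increase from $0$ to their limiting values $\chi$, $f$ and $2f$ on the cone. So $\Theta\le0$ and $\ell\le\frac54\sin2\epsilon$. Hopf's lemma for $\mathcal Lw+x\cdot Dw=0$ gives the lower bound on $\ell\ge w/r^2$.

Since $u_{rr}\ge\ell\ge2u/r^2$, the restriction of $u/r^2$ to each circle satisfies $f''+4f\le0$. So (9) gives $0\le N\tau\le\ell$.

It remains to bound $\theta_1$. The functions $|z_2/z_1|$ and $\varphi$ are polar coordinates for the projection $\Sigma\to\mathbb{CP}^1$, whose Jacobian is a constant multiple of $F_3/|z|^4$. By Lemma 2, $\varphi$ has no critical point in the interior or on the wall. It tends to $0$ at the origin. On the midline it equals $\arctan(N/\sqrt3)+\arctan(\sqrt3N)$, with $N\le q$. So $\varphi$ is at most its maximum on the cone. Now apply (3) and (C1). ∎

**Lemma 4.** *On an admissible expander, $F_1$ and $F_2$ are locally bounded below by positive multiples of $\epsilon$. The same holds for a cone $r^2f$ over the sector, even at the wall and lying in $\mathcal R$, with constant $\chi\ge0$, $F_1\ge0$, and $f>0=f(\pi/6)$ for $\theta<\pi/6$.*

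*Proof.* **Interior zeros of $F_2$.** At such a zero, $\mathcal Q=z_\parallel^2-3z_\perp^2=4\alpha_1\alpha_3$ is positive and $\nabla\arg\mathcal Q=0$. So $T\Sigma$ has the orthogonal basis $v=(\bar z_\parallel,-3\bar z_\perp)$ and $e^{i\Theta}(3z_\perp,z_\parallel)$. By (2),
$$-LF_2=\frac{2\big(8\operatorname{Im}z_\parallel^2-3\mathcal Q\sin2\Theta\big)}{\mathcal Q|v|^2}+\frac{2m\sin2\theta_2}{\mathcal Q}>0,\tag{10}$$
because $\arg z_\parallel=\theta_2\in(0,\pi/2)$ and $-\pi/2\le\Theta\le0$. This is impossible at a minimum.

**Interior zeros of $F_1$.** Write $\alpha_k(z)=X_k+iY_k$. We have $0<X_1<X_3$ and $Y_1\le0\le Y_1+Y_3$, so $|\alpha_1|<|\alpha_3|$.

Rotate $\Sigma$ by the constant angle $\chi/n\ge0$, evaluated at the zero. Then $\psi=\Theta=0$ at that point. Since $\theta_1<\theta_2<\theta_3$ and $|\alpha_1|<|\alpha_3|$, the new angles satisfy $0<\theta_2<\theta_3<-\theta_1<\pi/2$. With $z=x+iy$, it follows that $P(y)<0$ and $x\cdot y=\frac23\sum X_kY_k>0$.

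Put $\lambda=3\kappa/n$. The condition $\nabla F_1=0$ says that
$$v=v_1+iv_2=\tfrac P3(\bar\nabla\rho+\lambda z)$$
is tangent to $\Sigma$. As $\Theta=0$, an orthogonal tangent vector is obtained by rotating $\bar v$ through a right angle in $\mathbb R^2\otimes\mathbb C$. Let $\mathbf P$ be the trilinear form of the harmonic cubic $P$. Then (2) gives
$$LF_1=\operatorname{Im}\frac{\operatorname{tr}_\Sigma\bar\nabla^2P}{P}-2\langle\nabla\rho,\nabla\psi\rangle=\frac{24\,\mathbf P(x,v_1,v_2)}{P|v|^2}-2\lambda^2\langle\nabla R,\nabla w\rangle .$$

Identify $\mathbb R^2$ with a copy of $\mathbb C$ with imaginary unit $\mathbf j$, so that $\mathbf P(u,v,w)=\operatorname{Im}(uvw)$. Put $b=\lambda P/3$. Then
$$v_1=\mathbf j(\bar x^2-\bar y^2)+bx,\qquad v_2=-2\mathbf j\bar x\bar y+by .$$
The equation $\psi=0$ reads $3\mathbf P(x,x,y)=P(y)$. Hence
$$\mathbf P(x,v_1,v_2)=\tfrac13(4|x|^2+b^2)P(y)-b|z|^2\,x\cdot y .$$
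Since $\langle\nabla R,\nabla w\rangle\ge0$,
$$LF_1\le32|x|^2|v|^{-2}\sin\theta_1\sin\theta_2\sin\theta_3<0 .\tag{11}$$
This is again impossible at a minimum.

**The wall.** Here $\partial_\theta F_2=-\partial_\theta\theta_3<0$, so $F_2$ cannot vanish.

Suppose $F_1$ vanishes at a wall point. At distance $s$ along the normal, $F_1=O(s^2)$ and $\nabla F_1=O(s)$. Rotate so that $\psi=0$ there. Since $P\asymp s$, the tangent plane is within $O(s^2)$ of the plane used above. So (11) holds with the additional terms $-2\langle\nabla\rho,\nabla F_1\rangle+O(s)$, which tend to $-2\partial_s^2F_1\le0$. The right side of (11) has a negative limit. This contradicts $LF_1\ge0$ at a minimum.

**The midline.** For a cone, (1) gives $F_2\asymp\epsilon$, and $F_1>0$ if $\chi>0$. In the remaining cases $F_j$ is odd across the midline.

Suppose its normal derivative vanishes at a point. Along the normal, $F_j=O(\epsilon^3)$ and $\nabla F_j=O(\epsilon^2)$. Nonnegativity and Taylor expansion give $LF_j\ge-O(\epsilon^2)$. But (10) and (11) hold there up to $O(\epsilon^2)$, and in both $\theta_2$ is at least a positive multiple of $\epsilon$. This is a contradiction. ∎

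## 4. The maximum principle for $F_4$

### 4.1 Convexity of $\psi$ along the planes

At fixed $(\theta,a)$,
$$\psi=3a+\arg(1+3t\zeta-3\zeta^2-t\zeta^3),\qquad \zeta=-i\nu e^{-ia} .$$
Put $v=\nu^2$, $A=\nu t$ and $y=1-\sigma A+A^2$. Differentiation gives
$$k:=-\partial_\nu\psi=\frac{3\varsigma M}{\nu D}>0\qquad(0<\theta<\pi/6),$$
where
$$M=A(1-v)^2+4\sigma vy,$$
$$D=(1+3v)^2+A^2(3+v)^2-6\sigma A(1-v)^2-12\sigma^2v(1+A^2)+8\sigma^3Av .$$
Define $\Lambda=(\partial_\nu^2\psi+2m\ell k^2)/k$.

**Lemma 5.** *Let $z\in\mathcal R$ be an interior point of the sector with $\ell>0$. At both $z$ and $\tilde z$,*
$$\Lambda>\frac{4\nu}{1+\nu^2}\quad\text{if }\nu\le1,\qquad \Lambda\ge2-5.5\,\frac{\nu-1}\nu\quad\text{if }\nu\ge1 .$$
*If $d>0$, then $k\ge.3\varsigma\sigma$. If also $\nu\ge1$, then $k\le1.18\varsigma\tau$.*

*Proof.* Differentiating again, with $m=8$,
$$\nu\Lambda=\frac{D_1+42\sigma M}{D}-\frac{M_1}{M},$$
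where
$$M_1=4v\big[\sigma(1-2\sigma A+3A^2)-A(1-v)\big],$$
$$D_1=12v(1+3v)+6A^2(3+v)(1+v)+24\sigma Av(1-v-\sigma A).$$
Put $Z=\sigma y/A$, $g=\frac{12v}{1+3v}$ and $j=g-\frac{4v}{1+v}=\frac{8v}{(1+v)(1+3v)}$. We will use
$$D\le(1+3v)^2+A^2(3+v)^2,\qquad y\ge.86A^2,\qquad \sigma A\le2.94,$$
$$M_1-M\le Ab,\qquad\text{where } b=8\sigma vA-(1-v)(1+3v).$$

If $\sigma\ge\lambda A$, then $Z\ge\lambda+\lambda(1-\lambda)A^2$. For $v\le1$ we have $\sigma/A\ge\tau/t$, which decreases in $\epsilon$. We also have $t\le4/\nu$ and $\tau^2\le(25-16v)/(41v)$. For $v>1$ we use (5) and (6). This gives the following values.

| range | $v\ge\frac1{10}$ | $v\ge\frac15$ | $v\ge\frac13$ | $v\ge\frac12$ | $v\ge1$ |
|---|---|---|---|---|---|
| $\lambda$ | .12 | .16 | .3 | .45 | .59 |

We also have the identity
$$\begin{aligned}D_1-gD={}&\tfrac{6A^2(1-v)^2(3+v)}{1+3v}+6g\sigma A(1-v)^2+24\sigma Av(1-v)\\&+\sigma^2v\big[g(12+12A^2-8\sigma A)-24A^2\big].\end{aligned}$$
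It gives $D_1+8\sigma M\ge gD$ for $v\le1$. It also gives $D_1\ge gD$ for $v\ge\frac13$:

- on $[\frac13,\frac12]$ the bracket is at least $-16\sigma A$, and the third term absorbs it;
- on $[\frac12,1]$ the bracket is positive;
- for $v>1$ the bracket is at least $33$, while the third term is at least $-23\sigma^2v$.

*Case 1: $v\le\frac13$ and $3\sigma A\le1-v$.* Since $\sigma\le\frac32A$, we have $4\sigma v(1-j)\le jA(1-v)^2$. So $M_1-jM\le12\sigma vA^2-4Av(1-v)\le0$. Therefore $\nu\Lambda>g-j$, as required.

Outside Case 1, and for $v\le\frac13$,
$$D_1-2D=18v^2-2+4vA^2(3+v)+12\sigma A(1-v^2)+24\sigma^2v-16\sigma^3Av>0 ,$$
because $12A^2+24\sigma^2\ge16\sigma A$ and $4(1-v)(1-v^2)>2$. Thus, in all remaining cases with $v\le1$,
$$E:=\frac{D_1}D-\frac{4v}{1+v}\ge1 .$$

*Case 2: $v\le\frac1{10}$.* Here $E\ge1.63$, and
$$M_1-1.63M\le A\big[5.48\sigma Av-(1-v)(1.63+2.37v)\big]<0 .$$

*Case 3: $\frac1{10}\le v\le\frac12$.* It suffices to prove $42\sigma M^2>DAb$ when $b>0$. Write
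$$\frac MA=\frac{y}{2A^2}\,b+\Big[(1-v)^2+\frac y{2A^2}(1-v)(1+3v)\Big].$$
The AM–GM inequality gives $42\sigma M^2\ge84ZAb(1-v)(1.43+.29v)$. Since $D\le(3+v)^2(1+A^2)$, it is enough that
$$\lambda(1-\lambda)>\frac{(3+v)^2}{84(1-v)(1.43+.29v)} .$$
The right side is increasing. It is below $.103$, $.131$, $.186$ at $v=\frac15,\frac13,\frac12$. On the three corresponding intervals the left side is $.1056$, $.1344$, $.21$.

*Case 4: $v\ge\frac12$.* We have
$$84v\big(\lambda+\lambda(1-\lambda)A^2\big)^2>(1+3v)^2+A^2(3+v)^2 .$$
By convexity in $v$, only the endpoints of $[\frac12,1]$ and $[1,\frac{25}{16}]$ need checking. At $v=\frac12$ the difference is at least $2.25-2.9A^2+2.5A^4>0$. At the other endpoints all coefficients are positive.

Hence $42\sigma M/D>2A^2/y$. Also
$$\frac{M_1}M\le1+\frac{2A^2}y+\frac{(v-1)_+(1+3v)}{4vZ} .$$
So $\nu\Lambda>g-1\ge4v/(1+v)$ for $v\le1$, and $\nu\Lambda\ge2-3.5(\nu-1)$ for $v\ge1$.

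*Bounds on $k$.* Let $d>0$. Then $A\le.78$, $y\ge.94$ and $D\le37\nu$, so $k\ge12\varsigma\sigma\nu y/D\ge.3\varsigma\sigma$.

If also $\nu\ge1$, then $\sigma\le\frac54\tau\le5A/(6\nu)$. This gives $D\ge(1+3v)^2$. Also $y\le1+.41A^2\le1.25$. Therefore
$$k\le3\varsigma\tau\,\frac{(v-1)^2/.6+6.25\nu}{(1+3v)^2}\le1.18\varsigma\tau .\qquad∎$$

### 4.2 A Monge–Ampère equation on the space of planes

In this subsection $\theta,a,\nu,\dots$ denote the coordinates of $\tilde z$. We take either $c=12d^3$ with $d>0$, or $c\equiv0$. Put $\mathbf q=(\theta,a)$ and write
$$z=e^{ic}\big(s_1e^{ia}e_r-is_2e_\theta\big),\qquad \nu=s_2/s_1 .$$

In this unitary frame, $dz=\mathbf a+i\mathbf b$ with $\mathbf a=(ds_1+\sigma s_2\,d\theta,\ ds_2-\sigma s_1\,d\theta)$. For a vector $\xi=(\xi_1,\xi_2)$ in the $\mathbf q$-plane, with $\dot c=dc(\xi)$,
$$\mathbf b(\xi)=s_1\beta,\qquad \beta=(\xi_2+\nu\varsigma\xi_1+\dot c,\ \varsigma\xi_1+\nu\dot c).$$
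The Liouville form $\langle iz,dz\rangle$ equals $p\cdot d\mathbf q$, where
$$p(\xi)=s_1^2\big(\xi_2+2\nu\varsigma\xi_1+(1+\nu^2)\dot c\big),\qquad \partial_sp=2\mathbf b .$$
The determinant of $\xi\mapsto\beta$ is $-\omega$, where
$$\omega=\varsigma\big(1+c_a(1-\nu^2)\big)+c_\theta\nu\ge\varsigma .$$
So $(\mathbf q,p)$ are local coordinates.

Differentiating $p$ gives $dp_i-\mathcal A_{ij}dq^j=2\mathbf b(\partial_i)\cdot(\mathbf a-h\mathbf b)$. Here $\mathcal A$ is symmetric, $\mathcal A(\xi,\xi)=s_1^2\mathfrak a$, and
$$\mathfrak a=2h|\beta|^2-4\nu\sigma\xi_1\xi_2-2\sigma\varsigma(\nu^2-1)\xi_1^2+(1+\nu^2)c_{\xi\xi} .$$
The statement that $T\Sigma$ has phase $\eta\in(0,\pi)$ relative to $\Pi$ is
$$(\mathbf a^1-h\mathbf b^1)\wedge(\mathbf a^2-h\mathbf b^2)=(1+h^2)\,\mathbf b^1\wedge\mathbf b^2 .$$
Equivalently,
$$(dp_1-\mathcal A_{1j}dq^j)\wedge(dp_2-\mathcal A_{2j}dq^j)=\mathcal B\,dq^1\wedge dq^2,\qquad\mathcal B>0 .\tag{12}$$

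When $\chi=\kappa w$, we regard $h=\tan(a+2c+m\psi(z)+\kappa w)$ as a function of $(\mathbf q,\nu,w)$. Then $\mathcal A$ is homogeneous of degree one in $p$.

Let primes denote $\partial_\nu$. The operator $\mathcal D=\omega\partial_\nu^2-\omega'\partial_\nu+\omega''$ annihilates both components of $p/s_1^2$. Subtract from $\mathcal A(\xi,\xi)$ its tangent linear function of $p$. This shows that its second derivative in any non-radial $p$-direction is a positive multiple of
$$\mathcal T(\xi):=\tfrac12\mathcal D\mathfrak a .$$

To write $\mathcal T$, put
$$X=mk,\quad H=h-\ell,\quad x=\varsigma\xi_1,\quad G=\frac{2\sec^22\epsilon}{\varsigma},\quad \delta=\varsigma\xi_2+Gx,\quad \gamma=36d^2 .$$
Then $\dot c=\gamma\delta$, $h'=-(1+h^2)X$ and $h''=(1+h^2)X(\Lambda+2HX)$. Also
$$\mathcal D1=-2\varsigma c_a,\qquad \mathcal D\nu=-c_\theta,\qquad \mathcal D\nu^2=2\varsigma(1+c_a),$$
so $\mathcal D|\beta|^2=2\varsigma[x^2-\dot c(\xi_2+\dot c)]$. With $\hat\Lambda=\Lambda+\omega'/\omega$ we obtain
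$$\begin{aligned}\mathcal T={}&(1+h^2)X\omega\big[(\hat\Lambda+2HX)|\beta|^2-4\beta\cdot\beta'\big]\\&+2H\varsigma\big[x^2-\gamma\delta(\xi_2+\gamma\delta)\big]+72\varsigma d\,\delta^2-\gamma\mathcal E,\end{aligned}\tag{13}$$
where
$$\mathcal E=\sigma(3\varsigma\xi_2^2+4\varsigma x^2+2\gamma\delta^2)+4G\tau x^2 .$$
For $c\equiv0$, set $\gamma=d=0$ in (13). Note that $\Theta\le0$ gives $H\ge0$.

**Lemma 6.** *Let $z$ be as in Lemma 5, with $\eta>0$ and $\Theta\le0$. Use $c\equiv0$ if $d\le0$. Then $\mathcal T(\xi)>0$ for every $\xi\ne0$ satisfying*
$$(\beta_1+\nu\beta_2)(\nu\beta_1-\beta_2)\ge0 .\tag{14}$$

*Proof.* Assume $\beta_2\ge0$. Then (14) leaves two cases:

- (a) $\beta_1\le-\nu\beta_2$;
- (b) $\beta_1\ge\beta_2/\nu$.

If $\nu\le1$, both give $4\beta_1\beta_2\le\frac{4\nu}{1+\nu^2}|\beta|^2$. If $d\le0$ then $\nu\le1$, and Lemma 5 finishes the proof.

Now let $d>0$ and put $\Omega=\omega/\varsigma=1+\gamma(\varsigma(1-\nu^2)+G\nu)$. From (5), (6) and Lemma 5,
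$$\gamma\le.0582,\qquad 2\le G\le2.77,\qquad 1\le\Omega\le1.173,\qquad \hat\Lambda\ge.87 .$$
Moreover $\hat\Lambda\ge\Lambda$ for $\nu\le1$, and $\hat\Lambda\ge2-5.65(\nu-1)/\nu$ for $\nu\ge1$. We also have
$$\Omega\delta=\varsigma\beta_1+(G-\varsigma\nu)\beta_2,\qquad x=\beta_2-\gamma\nu\delta,\qquad \xi_2=\beta_1-\nu\beta_2+\gamma(\nu^2-1)\delta,$$
$$\beta\cdot\beta'=\beta_1\beta_2+\gamma\delta(\beta_2-\nu\beta_1),\qquad \mathcal E\le\sigma(3\xi_2^2+15.1x^2+2\gamma\delta^2).$$

In particular $|\delta|\le2.95|\beta|$ and $|\xi_2+\gamma\delta|\le1.9|\beta|$. Since $X^2\ge112d^2$,
$$\begin{aligned}2H\varsigma\gamma|\delta(\xi_2+\gamma\delta)|&\le2\varsigma d\delta^2+95\varsigma d^2H^2|\beta|^2\\&\le2\varsigma d\delta^2+\tfrac12(1+h^2)HX^2\omega|\beta|^2 .\end{aligned}$$
Therefore
$$\begin{aligned}\mathcal T\ge{}&(1+h^2)X\omega\big[\hat\Lambda|\beta|^2-4\beta\cdot\beta'\big]\\&+H\big[\tfrac32(1+h^2)X^2\omega|\beta|^2+2\varsigma x^2\big]+61\,d\delta^2-\gamma\mathcal E .\end{aligned}\tag{15}$$

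*Case (a).* Here $\delta\le G\beta_2$ and $0\le\beta_2-\nu\beta_1\le2.9|\beta_1|$, so $\beta\cdot\beta'\le0$. The first term of (15) is at least $8(k/\varsigma)\hat\Lambda|\beta|^2\ge2\sigma|\beta|^2$. On the other hand $|x|\le1.22|\beta|$ and $|\xi_2|\le1.75|\beta|$. So $\gamma\mathcal E\le33\gamma\sigma|\beta|^2<2\sigma|\beta|^2$.

*Case (b).* Here $\delta>0$, $\beta\cdot\beta'\le\beta_1\beta_2$ and $\Omega\delta\ge1.55\beta_2$. So $-.073\delta\le x\le.76\delta$ and $|\xi_2|\le1.37\delta$. This gives
$$\gamma\mathcal E\le15\gamma\sigma\delta^2\le10.2\,d\delta^2 .$$
We are done unless $B:=4\beta_1\beta_2-\hat\Lambda|\beta|^2$ is positive, which forces $\nu>1$. Split the negative term using $1+h^2=(h^2-\ell^2)+\varsigma^{-2}$.

For the first part, normalize $|\beta|=1$. Then $x\ge\beta_2-.16$ and $\beta_1\le1-\beta_2^2/2$. Hence
$$B-2.8x\le1.2\beta_2-2\beta_2^3-.42<0 .$$
Since $h+\ell\le\sqrt{1+h^2}/\varsigma$ and $2\sqrt3\,\varsigma/\sqrt\Omega>2.8$, AM–GM shows that the second term of (15) is at least $(h^2-\ell^2)X\omega B$.

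For the second part, $B\le11.3\frac{\nu-1}\nu\beta_1\beta_2$ and $\Omega^2\delta^2\ge4(2-\nu)\beta_1\beta_2$. So $B\le3.02(\nu-1)\Omega^2\delta^2$. By Lemma 5 and (6),
$$\varsigma^{-2}X\omega B\le8(1.18)(3.02)(1.07)\,\Omega^3d\delta^2\le50\,d\delta^2 .$$
Since $50+10.2<61$, we conclude that $\mathcal T>0$. ∎

### 4.3 Strictness

**Proposition 7.** *Let $\Sigma$ be an admissible expander, or a smooth limit of dilates of such, with $\chi=\kappa w$. A limit is not assumed to be a graph.*

1. *$\eta>0$ at interior points of the sector. This also holds for a Lagrangian cone in $\mathcal R$ with constant $\chi$ and $\eta\ge0$.*
2. *$F_4>0$ at interior points where $dw\ne0$.*
3. *On an admissible expander, $\eta>0$ everywhere, and $F_4$ is locally bounded below by a positive multiple of $\epsilon$.*

*Proof.* (1) If $\eta=0$, then (7) gives $dw=0$, so $T\Sigma=\Pi$. Along $\Pi$, the functions $a(\tilde z)$ and $c$ are constant, and $d\chi=0$ at the point. So $\partial_\nu\eta=mk\neq0$, contradicting $\eta\ge0$.

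(2) Suppose $F_4=0$. Since $w\ge0$ and $dw\ne0$, we have $\ell\ge w/r^2>0$. If $d\le0$ at the point, work with $c\equiv0$. The corresponding function $F_4$ is also nonnegative, and it vanishes at the point.

By (7), $d\mathbf q$ has rank one on $T\Sigma$. Let $\xi$ span its image, with $|\beta|=1$. In our frame, $T\Sigma$ has the oriented basis $e^{i\eta}\beta$, $(-\beta_2,\beta_1)$. Therefore
$$F_3=s_1^2\sin\eta\,(\beta_1+\nu\beta_2)(\nu\beta_1-\beta_2).$$
So $F_3\ge0$ gives (14), and $\mathcal T(\xi)>0$.

Change $\mathbf q$ linearly so that $\xi=\partial_1$. Then $(x,y)=(q^1,p_2)$ are coordinates on $\Sigma$. The function $\phi=q^2p_2-w$ satisfies $\phi_x=-p_1$ and $\phi_y=q^2$. Put $J=\phi_{yy}$. It is a nonvanishing multiple of $F_4$. Where $F_4>0$, the matrix $D_{\mathbf q}^2w-\mathcal A$ is positive definite, so $1/J=w_{22}$ is bounded below. Hence $J\ge0$ near the point.

Extend $\xi$ as $(1,\phi_{xy})$. Equation (12) becomes
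$$\phi_{xx}+\mathcal A(\xi,\xi)+\mathfrak bJ=0,\qquad \mathfrak b=\mathcal B+\mathcal A_{12}^2-\mathcal A_{22}(\phi_{xx}+\mathcal A_{11}).$$
Differentiate twice in $y$, using $\mathbf q_y=(0,J)$, $w_y=yJ$ and $p_{yy}=(-J_x,0)$. This gives
$$J_{xx}+2(\mathcal A_{12}+\mathcal A_{22}\phi_{xy})J_{xy}+\mathfrak bJ_{yy}=-D_p^2\mathcal A(\xi,\xi)[p_y,p_y]+O(|J|+|\nabla J|).\tag{16}$$
The operator on the left is elliptic near the point, since $\mathcal B>0$. The vector $p_y$ is not radial, because $dw\ne0$. So the right side is negative at a minimum of $J$, a contradiction.

(3) On the wall $\eta\ge\theta_1+\pi/2>0$, and on the midline $\eta=\pi/2$. By Lemma 2, $dw\ne0$ off the wall.

Suppose $w_r=0$ at a wall point. Then $w_{rr}=0$ there, and $Lw=0$ forces $\nabla^2w=0$. So $dF_3=0$, contradicting Lemma 2. Hence $F_4>0$ on the wall, by (8).

At a midline point, (14) holds strictly because $F_3>0$. The ratio $\sigma/\tau$ extends continuously to the midline.

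- If its value exceeds $1$, use the smooth function $c=12d^3$. Lemma 6 gives $\mathcal T>0$ at nearby interior points.
- Otherwise use $c\equiv0$. This does not change the normal derivative of $F_4$, since $c=O(\epsilon^3)$. Now $\nu\le1$ at the point. Lemma 5, formula (13) and strictness in (14) again give $\mathcal T>0$ at nearby interior points.

In both cases Hopf's lemma applies to (16). ∎

## 5. A path of cones

**Proposition 8.** *There is a path $f_s$, $0\le s\le1$, continuous in $C^\infty$, such that:*

- *$f_s=s\cos3\theta$ for small $s$;*
- *$f_s$ is good for $0<s<1$;*
- *$f_1\neq0$ and $\mathbb F(D^2(r^2f_1))=0$.*

*Proof.* We first study cones of constant phase $\chi=\chi_0$ over the sector. Their ODE has a regular singular point at the wall. The solutions that are even at the wall depend smoothly on $\chi_0$ and on
$$\varphi_0=\varphi(0)=\frac{na(0)+\chi_0}{m+1} .$$
Changing $\chi_0$ at fixed $\varphi_0$ multiplies the cone by a unit complex number. So $\partial f/\partial\chi_0=-(1+\ell^2+N^2)/2n\ne0$. The condition $f(\pi/6)=0$ therefore determines $\chi_0$ locally as a function of $\varphi_0$.

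**Step 1: small $\varphi_0$.** In the variable $X=\cos3\theta$, the linearized homogeneous equation is
$$9(1-X^2)F''-9(m+1)XF'+2nF=0 .$$
Its regular solution is $F={}_2F_1(-\frac23,m+\frac23;\frac{m+1}2;\frac{1-X}2)$. All coefficients of this series after the first are negative. So $F'>0$, $F''<0$ and $F'''>0$ on $[0,1]$, and the equation gives $F(0)>0$.

To first order, and up to a positive factor, $f=F-F(0)$ and $\chi_0=2nF(0)>0$. Also
$$(m+1)F_1=(m+1)(6F-9XF')=2F-9(1-X^2)F''>0 .$$
The differentiated equation gives $-XF''\le\frac{3m+5}{9m+27}F'<\frac13F'$. Hence $f\le\frac32XF'$, and (1) gives $F_2\ge8XF'-4f\ge2XF'$. Thus (C1), (C2) and $\chi_0>0$ hold for small $\varphi_0>0$.

**Step 2: a priori bounds.** *Consider such a cone lying in $\mathcal R$, with $\chi_0\ge0$, $\varphi_0\le126^\circ$, and $F_1>0$ for $\theta<\pi/6$. We claim that $\varphi_0<126^\circ$ and that (C1) holds.*

Its link projects to a geodesic of the metric $W^2g_{S^2}$ on the unit sphere $\mathbb{CP}^1$, where $W=U^4$ and $U=|P|^2/2|z|^6$. Use polar coordinates $(s,\varphi)$ about the wall point, and put $b=\cos s$, $\gamma=\varphi-90^\circ$ and $S=\sin^2\gamma$. Then
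$$U=(1-b)U_2,\qquad U_2=(1+\tfrac b2)^2-\tfrac34(1-b^2)S .$$
Let $\vartheta$ be the angle of the curve from the radial direction, so that $\dot s=\cos\vartheta$ and $\dot\varphi\sin s=-\sin\vartheta$. The geodesic equation and the definition of $F_1$ give
$$\dot{\mathfrak m}=-W_\varphi\quad\text{for }\ \mathfrak m=W\sin s\sin\vartheta,\qquad nF_1=\varphi+2\mu-3\vartheta .\tag{17}$$

*The sign of $\gamma$ is constant.* Regard the real points as the equator. Let $\lambda$ be longitude, measured from the wall point, and let $\varpi$ be the cosine of latitude. Then $U=1-\frac34\varpi^2-\frac14\varpi^3\cos3\lambda$. The angular momentum about the pole has derivative $W_\lambda$, which has the sign of $\sin3\lambda$.

If $\varphi_0<90^\circ$, the longitude therefore increases until the curve meets the midline $\lambda=60^\circ$. If $\varphi_0=90^\circ$, the curve is a meridian. In both cases $\varphi\le90^\circ$, $q\le1$ and $\chi_0<90^\circ$, which gives (C1).

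If $\varphi_0>90^\circ$, the curve can return to $\gamma=0$ only after reaching $\lambda=-60^\circ$. The Schwarz–Christoffel form $P^{-2/3}(z_1dz_2-z_2dz_1)$ maps the hemisphere to an equilateral triangle, whose base is the real arc $0\le\theta\le\pi/3$. Along our curve the form has argument $-nF_1/3\in(-\pi,0)$, so the height above the base strictly increases. The meridian $\lambda=-60^\circ$ lies at or above the height of the centre, and the meridian $\lambda=0$ lies at or below it. So no return is possible.

Assume now that $\varphi_0>90^\circ$. Then $\gamma>0$ throughout. By (17), $\mathfrak m$ increases, $0<\vartheta<\varphi/3$, $s$ increases and $\gamma$ decreases. At the endpoint,
$$b=-\xi/2,\qquad S=S_e:=\frac{3\xi^2}{4-\xi^2},\qquad\text{where }\ \xi=\frac{q^2-1}{q^2+1}\le\frac9{41} .$$
So $b\ge-.11$ throughout, and $S_e\le.0366$. At the endpoint we also have $\chi_0=\vartheta_\perp-\vartheta$, where $\sin s\sin\vartheta_\perp=\frac12\sqrt{1-\xi^2}$. Thus $\chi_0\le30^\circ$, which gives the last inequality of (C1). Since $\chi_0\ge0$,
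$$\mathfrak m_{\rm end}\le\tfrac12\big(1-\tfrac34\xi^2-\tfrac14\xi^3\big)^4\sqrt{1-\xi^2}\le\tfrac12(1-S_e)^{9/2}.\tag{18}$$

*The value $q=5/4$ is impossible.* In that case the middle expression in (18) is below $.417$. Along the curve, $U\ge(1-b^2)(1-.83S)$. The log-concave function $(1-.83S)^3\sin2\gamma$ exceeds $.34$ both at the endpoint value of $\gamma$ and at $36^\circ$. Since $-W_\varphi=3U^3(1-b)\sin^2s\sin2\gamma$,
$$\mathfrak m_{\rm end}\ge1.02\int_{-9/82}^1(1-b)(1-b^2)^{7/2}\,db\ge1.02\Big(\frac{35\pi}{256}-\frac19+\frac9{82}\Big)>.43 .$$
This is a contradiction.

*The value $\varphi_0=126^\circ$ is impossible.* We first show that
$$\tan\vartheta\le\frac{2(1-b)}{7b}\qquad\text{for }b\ge\tfrac14 .\tag{19}$$
This holds initially, because $\vartheta=\frac4{33}s^2\sin2\gamma+o(s^2)$. By (17),
$$\frac{d\vartheta}{ds}=-\tan\vartheta\Big(\cot s+\frac{W_s}W\Big)+\frac{3\sin s\sin2\gamma}{U_2} .$$
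So a first contact in (19) is excluded if
$$\frac{U_2}{b^2+\frac4{49}(1-b)^2}+\frac{U_2}{1+b}+3(2+b)-\frac{3S(1-b)(1+3b)}b>\tfrac{21}2\sin2\gamma .$$
We have $3S\le1.04$ and $U_2\ge.74+b+.51b^2$. On $[\frac14,1]$, the first two terms are therefore at least $2.25/b$ and $.8$. The left side is at least $1.21/b+6.12b+4.72>10$, and the right side is less than $10$. This proves (19).

Integrating (19) gives $\gamma\ge36^\circ-\frac27\log\frac52\ge21^\circ$ at $b=\frac14$. For $-.11\le b\le\frac14$ and $S\le.13$, concavity in $b$ gives $U\ge.949-.53S$. By (17),
$$-\frac{d(\mathfrak m^2)}{dS}=6(1-b)(1-b^2)^2U^7\ge3.95(.949-.53S)^7 .$$
Integrating from $S_e$ to $\sin^221^\circ$,
$$\mathfrak m_{\rm end}^2\ge.93\big[(.949-.53S_e)^8-.363\big].$$
The right side minus $\frac14(1-S_e)^9$ decreases on $[0,.0366]$. At $.0366$ it exceeds $.181-.179>0$. This contradicts (18), and the claim is proved.

**Step 3: continuation.** Increase $\varphi_0$ as long as $\chi_0>0$, $\varphi_0<126^\circ$, (C1) and (C2) hold. These conditions are open. Let $\varphi_*$ be the first value at which the continuation stops.

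The links have bounded length, since $\theta,\ell,N$ are monotone and bounded. They converge to a geodesic that meets a zero of $P$ only at its starting point. It meets the midline transversally, since the midline is itself a geodesic.

Thus $\eta>0$ at both ends of the limit, and in the interior by Proposition 7(1). So the limit cone is a smooth graph. Lemma 4 and Step 2 show that all the conditions persist, except possibly $\chi_0>0$. Hence $\chi_0(\varphi_*)=0$. This gives the special Lagrangian cone $f_1$.

**Step 4: smoothing at the midline.** Replace the equation $\chi=\chi_0$ by $\chi=\chi_0\tanh(MX)$, where $X=\cos3\theta$.

As $M\to\infty$, the solutions and their parameter derivatives converge in $C^1[0,\pi/6]$, and smoothly near the wall, while $f''$ stays bounded. After dividing $f$ and $\chi_0$ by $\varphi_0$, this convergence is uniform for $0\le\varphi_0\le\varphi_*$.

The implicit function theorem gives a nearby family with $f(\pi/6)=0$. Its members extend smoothly by odd reflection. The two equations coincide when $\chi_0=0$. So the new family also has $\chi_0>0$ for $0<\varphi_0<\varphi_*$, and it ends at $f_1$.

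For large $M$, conditions (C1) and (C2) persist. Only $F_1$ near the midline needs comment. There $\psi/\epsilon$ converges uniformly, and it is positive when $\varphi_0$ is near $\varphi_*$. For the other parameters the term $\chi_0\tanh(MX)/\epsilon$ dominates.

The first part of (C3) is clear. For the second,
$$-\mathcal L\chi=\chi_0M\operatorname{sech}^2(MX)\big[2M\tanh(MX)|\nabla X|^2-\mathcal LX\big].$$
Near the wall, $\mathcal LX<0$ and $h=h_0$. Elsewhere $|\nabla X|$ is bounded below, and
$$|\mathcal LX|\le C(X+|\Theta|)\le C'\tanh(MX),\qquad h-h_0\le CX .$$
Since $MX\operatorname{sech}^2(MX)\le\tanh(MX)$, condition (C3) holds for large $M$. Fix such an $M$.

**Step 5: joining to $s\cos3\theta$.** At small amplitude, the inequalities defining goodness follow from their strict linearizations, which are convex conditions. They hold for the initial direction of the family in Step 4.

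They also hold for $f=X$. Indeed, to first order $\chi=29X$, $\psi=-3X$, $F_2\ge4X$ and $-\mathcal L\chi=81\chi$. So the two families can be joined by a segment at small amplitude. ∎

## 6. Proof of Theorem 1

### 6.1 Two standard facts about expanders

**Deformation.** *An expander asymptotic to $f$ deforms to expanders asymptotic to all nearby cones, with differentiable dependence in the weighted norms below.*

Let $\mathcal X^k$ consist of the odd invariant functions $v$ with $\langle x\rangle^jD^jv\in C^{0,1/2}(\mathbb R^n)$ for $j\le k$. Let $\mathcal Y^k$ consist of those for which $v$, $D^2v$ and $x\cdot Dv$ satisfy these bounds. Write $u$ as a cutoff of $r^2f$ plus $v\in\mathcal Y^k$. The expander operator is then a smooth map into $\mathcal X^k$, with linearization $\mathcal L+x\cdot D-2$.

By Lunardi's Schauder theorem [L], this uniformly elliptic operator with linearly growing drift has, for each datum in $C^{0,1/2}(\mathbb R^n)$, a unique bounded solution. That solution lies in $C^{2,1/2}(\mathbb R^n)$.

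The weighted bounds follow by induction on $j$. The function $\langle x\rangle^jD^jv$ grows at most linearly, by the previous step. It solves an equation of the same type, with controlled right side and zeroth-order coefficient $-2+O(r^{-2})$. The maximum principle outside a large ball bounds it, and the Schauder estimate applies again. So the linearization is an isomorphism $\mathcal Y^k\to\mathcal X^k$ for each $k$, and the implicit function theorem applies.

**Uniform asymptotics.** *For expanders asymptotic to the cones $f_s$, the bounds $|D^j(u-r^2f_s)|\le C_jr^{-j}$ hold uniformly outside a fixed ball.*

The dilates of the graph by $\sqrt{2\mathsf t}$ form a mean curvature flow in time $\mathsf t$. It starts smoothly from the cone away from the vertex. By pseudolocality [CY], a smooth flow that is initially a graph of bounded curvature in a ball has uniformly bounded curvature in a smaller ball, for a definite time.

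Local derivative estimates then give uniform smooth convergence to the cone on annuli. In particular $|D^jw|\le C_jr^{-j}$ for large $r$, since $w=-\mathbb F(D^2u)$. Integrating $\partial_r(u/r^2)=w/r^3$ gives the assertion.

### 6.2 Admissibility is open, and holds for small $s$

By Lemmas 2 and 4 and Proposition 7, the inequalities are strict on compact annuli. They also have nonzero normal derivatives on the edges where they vanish by symmetry. By (8), the strict inequalities for $\eta$ and $F_4$ imply $w_r>0$.

At infinity, $w$ tends to the function $\chi$ of the cone, and $rw_r=-\mathcal Lw$. By (8), $r^2F_4/\sin\eta$ converges in $C^1$ to the last expression in (C3). So (C2) and (C3) give uniform strictness at infinity.

At the origin put $Q=r^3\cos3\theta$. The leading Taylor term of $u$ is an odd invariant harmonic polynomial that is nonnegative on the sector. It is not orthogonal to $Q$ on the sphere, so it equals $bQ$ with $b>0$. Thus $u=(b+b_1r^2+O(r^4))Q$. The equation gives $(2n+12)b_1+54mb^3=-b$, and $\psi=(6b_1+54b^3+O(r^2))Q$. To leading order,
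$$F_1\sim\Big(\frac{9b}{416}+\frac{27b^3}2\Big)Q,\quad F_2\sim6br\sin\epsilon,\quad F_3\sim3br^3\sin3\theta,\quad F_4\sim3bQ .$$
These signs are stable under perturbation. Hence admissibility is open for $0<s<1$.

For small $s$, deform the zero solution. Then $u_s/s\to Q\,\Gamma(r^2/2)$, where
$$\Gamma(y)=\int_0^1e^{-y\lambda}\lambda^{-1/2}(1-\lambda)^{29/2}\,d\lambda$$
solves $2y\Gamma''+(n+6+2y)\Gamma'+\Gamma=0$. To first order in $s$,
$$w=Q(\Gamma+2y\Gamma')=29\cdot2^{3/2}\cos3\theta\int_0^ye^{-\lambda}\lambda^{1/2}(1-\lambda/y)^{27/2}\,d\lambda,$$
$$F_1=3Q\int_0^1e^{-y\lambda}\lambda^{1/2}(1-\lambda)^{27/2}\Big(\frac3{26}+\lambda\Big)d\lambda .$$
So $w_r$, $F_3=-w_\theta$ and $F_1$ have the required strict signs. Since $\Gamma'<0$, we have $\ell\le3u/r^2$, and (1) gives $F_2\ge2u/r^2$. The expansions at zero and infinity remain uniform after division by $s$. Hence $u_s$ is admissible for small $s>0$.

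### 6.3 The Hessian bound

**Proposition 9.** *The admissible expanders asymptotic to the cones $f_s$ have uniformly bounded Hessians.*

*Proof.* Let $\mathrm{II}$ be the second fundamental form of the full graph in $\mathbb C^{26}$. By §6.1 we need only consider a bounded region.

**Step 1: $|z|\,|\mathrm{II}|$ is uniformly bounded.** Otherwise, rescale by $|\mathrm{II}|$ about points $z_j$ that maximize this quantity. The limit is a complete, smooth, non-flat special Lagrangian. There are two cases.

*Suppose $|\alpha_1(z_j)|\,|\mathrm{II}|(z_j)\to\infty$.* The group orbits have curvature $O(1/|\alpha_1|)$, so the limit is $\Sigma_\infty\times\mathbb R^{24}$. The surface $\Sigma_\infty$ is special Lagrangian in $\mathbb C^2$. Hence it is a complex curve for another complex structure.

The inequality $F_3\ge0$ holds on both sides of the midline. It confines the tangent lines of $\Sigma_\infty$ to a closed hemisphere. By completeness, $\Sigma_\infty$ is the graph of an entire holomorphic function with bounded derivative. So it is flat, a contradiction.

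*Suppose $|\alpha_1(z_j)|\,|\mathrm{II}|(z_j)$ stays bounded.* The stabilizer $\mathrm{Spin}(9)$ of the wall preserves the splitting $\mathbb R^{26}=\mathbb R\oplus\mathbb R^9\oplus\mathbb R^{16}$. On the rescaled balls, $\theta$ and $N$ tend to $0$, and $a,\theta_2,\theta_3$ tend to a common constant $a_\infty$.

The angles of $T\Sigma$ relative to $\Pi_0$ lie in $[0,\pi/2]$, and so does $\theta_1+\pi/2$. So every tangent plane of the limit has all its angles in $[0,\pi/2]$ relative to the fixed plane
$$e^{ia_\infty}\mathbb R\oplus(-i)\mathbb R^9\oplus e^{ia_\infty}\mathbb R^{16} .$$
After rotation by $\pi/4$, the limit is an entire gradient graph with Hessian eigenvalues in $[-1,1]$. Such a special Lagrangian graph is flat [Y1, TW]. This is again a contradiction.

**Step 2: no tangent plane becomes vertical.** Suppose $|D^2u_j(x_j)|\to\infty$. The eigenvalues $\tan\theta_k$ are bounded in $\mathcal R$, so it is the planar Hessian that blows up.

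Dilate about the origin so that $|z_j|=1$. By Step 1 and elliptic estimates, we obtain a smooth local limit with $\chi=\kappa w$. Its planar tangent space $T$ at the limit point meets $i\mathbb R^2$ nontrivially. We exclude this at each possible location.

*At the wall.* The full tangent space is $\mathrm{Spin}(9)$-invariant, because the $\mathrm{Spin}(9)$-orbits of $z_j$ shrink to a point while the curvature stays bounded. So $T$ contains $e^{i\theta_1}e_\theta$, with $\theta_1\ge-85.2^\circ$. Its other angle lies in $[a,-\theta_1]$, since $\Theta\le0$. So $T$ is a graph.

*At the midline.* Here $\Theta=0$, so $T$ can only be $i\mathbb R^2$. Then $d\epsilon=0$, while $dw=x\cdot dy\ne0$. This contradicts $|w|\le\frac54r^2|\sin2\epsilon|$.

*In the interior.* Proposition 7 gives $0<\eta\le\eta_0\le\pi/2-a$. In the frame of $\Pi_0$, a vertical vector has the form $\zeta=(ie^{-ia}v_1,v_2)$ with $v_1,v_2$ real. So
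$$\operatorname{Re}\zeta\cdot\operatorname{Im}\zeta=\ell\,|\operatorname{Im}\zeta|^2 .$$

If $dw\ne0$, then $F_4>0$ by Proposition 7. So both angles of $T$ relative to $\Pi_0$ lie in $(0,\eta_0)$. Every nonzero $\zeta\in T$ then has $\operatorname{Re}\zeta\cdot\operatorname{Im}\zeta>\ell\,|\operatorname{Im}\zeta|^2$, and is not vertical.

If $dw=0$, then $T$ is spanned by $z=(s_1,s_2)$ and $e^{i\eta_0}(-s_2,s_1)$, with $s_1>0$. The condition $\operatorname{Im}\zeta_2=0$ forces $\zeta$ to be a multiple of $z$, which is not vertical. ∎

### 6.4 Conclusion

Suppose that the third derivatives of these admissible expanders were uniformly bounded. By Proposition 9, §6.1 and Schauder estimates, the family would be precompact. The set of $s\in(0,1)$ that carry an admissible expander would be closed. By §6.2 it is open and nonempty, so it would be all of $(0,1)$.

Letting $s\to1$, we would obtain a smooth expander asymptotic to $f_1$. It would satisfy $w(0)=0$, $w_r\ge0$ on the sector, and $w\to0$ at infinity. So $w\equiv0$ and $u=r^2f_1$. But a smooth, odd, two-homogeneous function is zero, whereas $f_1\ne0$.

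Hence there are admissible expanders $u_j$ with
$$K_j=\max|D^3u_j|=|D^3u_j(x_j)|\to\infty .$$
By Proposition 9 and Step 1 of its proof, $K_j|x_j|$ is bounded. Put $U_j(x)=K_j^2u_j(x/K_j)$. These functions are odd and invariant. They have uniformly bounded Hessians, and $|D^3U_j|\le1$ with equality at $K_jx_j$. They solve
$$\mathbb F(D^2U_j)=K_j^{-2}(2U_j-x\cdot DU_j).$$

By Schauder estimates, a subsequence converges smoothly on compact sets. The limit $u$ is an entire solution of $\mathbb F(D^2u)=0$ with bounded Hessian, and $|D^3u|=1$ at some point. It is real-analytic by elliptic regularity. This proves Theorem 1. ∎
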